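\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,esint,enumerate,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\curl}{\operatorname{curl}}

\begin{document}
\title{Self-improvement of Poincar\'e inequalities for differential forms\\
and Meyers estimates for Hodge--Maxwell systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Poincar\'e inequality for differential forms is an open-ended
condition. If a doubling weighted domain or manifold supports scale-invariant
$L^p$ Poincar\'e inequalities for forms of degree at most $k$, with
$1<p<\infty$, then it supports them with a smaller exponent on the right-hand
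side. Moreover, a gauge can be chosen which obeys a pointwise potential
estimate. The boundary condition may be tangential, natural or mixed. Degree
zero gives the Keith--Zhong theorem in this setting and Lewis's theorem on
uniformly fat sets, and the top degree gives the openness of the Muckenhoupt
classes. We also show that the $L^2$ inequalities alone imply higher
integrability up to the boundary for Hodge--Maxwell systems with arbitrary
bounded measurable elliptic coefficients. No boundary charts are required.
\end{abstract}

\section{Introduction}
Let $\Omega\subset\R^n$ be open and let $A,B$ be uniformly elliptic tensors.
The Hodge--Maxwell system for a $k$-form $u$ is
\begin{align}\label{system}
\left\{\begin{aligned}
d^\ast(A(x)du)&=f+d^\ast F&&\text{in }\Omega,\\
d^\ast(B(x)u)&=d^\ast G&&\text{in }\Omega,\\
\nu\wedge u&=0&&\text{on }\partial\Omega.
\end{aligned}\right.
\end{align}
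It contains elliptic systems in divergence form ($k=0$) and the time-harmonic
Maxwell equations ($n=3$, $k=1$). Kumar and Sil \cite{KS} proved
$\mathrm{BMO}$ and $L^p$ estimates for such systems when $\partial\Omega$ is
$C^2$ and $A,B$ are small multipliers of $\mathrm{BMO}$. These coefficients may
be discontinuous, but they cannot jump across an interface. For general
measurable coefficients, Meyers's example \cite{Me} shows that the most one can
expect is an $L^s$ estimate for some $s>2$.

For forms, the $L^s$ theory up to the boundary has been developed on domains
which can be flattened by smooth or bi-Lipschitz charts, see \cite{ISS,Mi,MM}.
In a chart one has explicit homotopy operators \cite{IL,CM}. They give a
Sobolev--Poincar\'e inequality with an exponent below $2$, which is the usual
input for Gehring's lemma.

For functions no chart is needed, because the smaller exponent comes for free.
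With Dirichlet conditions this is Lewis's theorem \cite{Le} that a uniformly
$p$-fat set is uniformly $q$-fat for some $q<p$. With natural conditions it is
the theorem of Keith and Zhong \cite{KZ} that a $p$-Poincar\'e inequality on a
complete doubling space implies a $q$-Poincar\'e inequality for some $q<p$.
Meyers estimates were deduced from these results in \cite{KK} and \cite{AC}.
The proofs in \cite{Le,KZ} and the later ones in \cite{EB,LTV} rely on scalar
potential theory, on truncation and Lipschitz extension of functions, or on
concatenation of curves. We know of no counterpart of these theorems for forms.

We prove such a counterpart in every degree. The hypothesis is that in each
ball, each admissible form $v$ of degree at most $k$ satisfies
\begin{align}\label{intro PI}
\Big(\fint_{B_r}|v-z|^p\,d\m\Big)^{1/p}
\le Cr\Big(\fint_{B_{\lambda r}}|dv|^p\,d\m\Big)^{1/p}
\end{align}
for some $z$ which is the differential of an admissible form, or is constant in
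degree zero. Here $\m$ is a doubling weighted measure, and admissibility
encodes the boundary condition.

Our main results are Theorems \ref{open}, \ref{pointwise} and \ref{HM}.
Theorem \ref{open} says that \eqref{intro PI} then holds with an exponent $q<p$
on the right, where $q$ depends only on the constants in the hypothesis.
Theorem \ref{pointwise} strengthens this to a pointwise bound, which yields the
Poincar\'e inequality at every larger exponent as well as Sobolev, exponential
and $L^\infty$ estimates. Theorem \ref{HM} says that \eqref{intro PI} with
$p=2$ implies $u,du\in L^s$, for some $s>2$, for solutions of \eqref{system}
with measurable coefficients, which may degenerate like the weight. Systems
with $p$-growth are treated in Theorem \ref{meyers}. For Maxwell's equations we
obtain the following. Here $H_0(\curl;\Omega)$ is the closure of
$C_c^\infty(\Omega;\mathbb{C}^3)$ in the graph norm of $\curl$, and fields are
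extended by zero.

\begin{theorem}\label{maxwell}
Let $\Omega\subset\R^3$ be bounded and open. Suppose there are
$C_P,\lambda\ge1$ and $r_0>0$ such that for every ball $B_r$ centred on
$\partial\Omega$ with $r\le r_0$,
\begin{enumerate}[(i)]
\item $\|\psi\|_{L^2(B_r)}\le C_Pr\|\nabla\psi\|_{L^2(B_{\lambda r})}$ for all
$\psi\in H^1_0(\Omega)$;
\item for every $v\in H_0(\curl;\Omega)$ there is $\psi\in H_0^1(\Omega)$ with
\[
\|v-\nabla\psi\|_{L^2(B_r)}\le C_Pr\|\curl v\|_{L^2(B_{\lambda r})}.
\]
\end{enumerate}
Let $\varepsilon,\mu:\Omega\to\mathbb{C}^{3\times3}$ be measurable, with norms
at most $1/\gamma$ and Hermitian parts at least $\gamma>0$. Then there is
$s_0=s_0(C_P,\lambda,\gamma)>2$ with the following property. If $\omega\ne0$
and $E,H\in L^2(\Omega;\mathbb{C}^3)$ solve
\begin{align*}
\left\{\begin{aligned}
\curl H&=i\omega\varepsilon E+J_e&&\text{in }\Omega,\\
\curl E&=-i\omega\mu H+J_m&&\text{in }\Omega,\\
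E-E_0&\in H_0(\curl;\Omega),
\end{aligned}\right.
\end{align*}
and $J_e,J_m,E_0,\curl E_0\in L^s(\Omega)$ with $2\le s\le s_0$, then
\[
\|(E,H)\|_{L^s(\Omega)}\le C\big(\|(E,H)\|_{L^2(\Omega)}
+\|(J_e,J_m,E_0,\curl E_0)\|_{L^s(\Omega)}\big),
\]
where $C$ depends only on $C_P,\lambda,r_0,\gamma,\omega$ and
$\operatorname{diam}\Omega$.
\end{theorem}

The hypotheses concern only $L^2$ and do not involve $\varepsilon$ or $\mu$.
They hold, for example, if the conductor $\R^3\setminus\Omega$ is the closure
of a uniform domain, whose boundary may be fractal. We do not claim that they
are necessary for the estimate, and we do not determine the best exponents.

The difficulty is that forms cannot be truncated like functions. We avoid
truncation by reversing the usual order of the argument: the Meyers estimate is
proved first, and the improved Poincar\'e inequality is deduced from it. The
starting point is that \eqref{intro PI} allows one to write
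\[
dv=du+\xi,\qquad u\text{ small in }L^p,\quad\xi\text{ bounded}.
\]
Since $\xi$ is bounded, pairing it with the flux of a solution costs only the
$L^1$ norm of the flux. This gives a reverse H\"older inequality without any
Sobolev inequality. The resulting higher integrability of an auxiliary
minimizer then lets us pair its flux with forms controlled only in $L^q$.

Several ingredients are classical. The splitting is a quantitative form of
Weil's \v{C}ech--de Rham argument \cite{We}, a method familiar in $L^p$
cohomology (see \cite{GKS}). For $k=0$ it is the usual discrete convolution. We
also use the lemma of Gehring and Giaquinta--Modica \cite{Ge,GM}. The idea that
gradient estimates can improve a Poincar\'e inequality appears, for functions
and the heat semigroup, in \cite{BCF}. For functions, potential estimates like
the one in Theorem \ref{pointwise} are in \cite{HK}.

Section \ref{notations} fixes the setting. Section \ref{spaces} defines the
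Poincar\'e inequalities and gives examples. Section \ref{crucial} proves the
splitting and the basic higher integrability estimate, and Section \ref{main}
contains the main results.

\section{Notations}\label{notations}
We fix integers $n\ge2$, $N\ge1$, $0\le k\le n-1$ and an exponent
$1<p<\infty$, with $p'=p/(p-1)$.
\begin{itemize}
\item $M$ is an $n$-dimensional Riemannian manifold, not necessarily complete.
It carries a distance, written $|x-y|$, which induces its topology and is at
most the geodesic distance. Balls $B_r(x)$ and Lipschitz constants refer to
this distance, and we omit the centre when it is fixed. The main examples are
$\R^n$ and its open subsets.

\item $d\m=w\,d\mathrm{vol}$ with $w>0$ a.e. Balls have finite measure, and
$\m$ is doubling:
\begin{align}\label{doubling}
\m(B_r(x))\le C_D(r/\rho)^Q\,\m(B_\rho(x))\qquad\text{for }0<\rho\le r.
\end{align}
Integrals and Lebesgue spaces refer to $\m$ unless $dx$ is written. We put
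$\|v\|_{s,U}=(\fint_U|v|^s)^{1/s}$.

\item Forms take values in $\R^N$. The exterior derivative $d$ is taken in the
sense of distributions, and $\langle\cdot,\cdot\rangle$ is the pointwise scalar
product.

\item A \emph{$\rho$-partition} consists of a maximal $\rho/2$-separated set
$\{x_i\}\subset M$ and $C/\rho$-Lipschitz functions $\varphi_i\ge0$ such that
$\sum\varphi_i=1$ and $\varphi_i=0$ outside $B_\rho(x_i)$. It exists by
\eqref{doubling}, and for each $L$ the balls $B_{L\rho}(x_i)$ have bounded
overlap. Recall that $d\varphi=0$ a.e.\ on $\{\varphi=0\}$ if $\varphi$ is
Lipschitz.

\item The letters $C,L\ge1$ and $c>0$ denote constants which may change from
line to line. They depend only on the \emph{data}: $n,p,C_D,Q$, the constants
$C_P,\lambda$ of Definition \ref{def PI}, and the ellipticity constant $\gamma$
if there is one. Further dependence is shown by a subscript.
\end{itemize}

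\section{Function spaces}\label{spaces}
\subsection{Boundary conditions and Poincar\'e inequalities}
\begin{definition}
An \textbf{admissible complex} is a family of linear spaces $V^j$ of $j$-forms
$v$, with $v,dv\in L^1_{\mathrm{loc}}(d\mathrm{vol})\cap L^p$, such that
$dV^j\subset V^{j+1}$ and $\varphi V^j\subset V^j$ for every Lipschitz function
$\varphi$ with bounded support.
\end{definition}
Note that then $d\varphi\wedge v=d(\varphi v)-\varphi\,dv\in V^{j+1}$. The
following complexes are admissible.
\begin{itemize}
\item The \emph{tangential complex} of an open set $\Omega\subset M=\R^n$, with
$w=1$, is the closure of the smooth forms compactly supported in $\Omega$ under
the norm $\|v\|_{L^p}+\|dv\|_{L^p}$.
\item The \emph{natural complex} consists of all $v$ with
$v,dv\in L^1_{\mathrm{loc}}(d\mathrm{vol})\cap L^p$. For $M=\Omega$, mixed
conditions arise if we also require $v$ to vanish near a given part of
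$\partial\Omega$.
\item The \emph{flat complex} on $M=\R^n$ consists of the compactly supported
$v$ with $v,dv\in L^\infty$. In degree zero these are Lipschitz functions.
\end{itemize}

From now on an admissible complex is fixed. For a ball $B_r$, let $Z^0(B_r)$ be
the set of elements of $V^0$ which are constant on $B_r$, and let
$Z^j(B_r)=dV^{j-1}$ for $j\ge1$.

\begin{definition}\label{def PI}
Let $1\le q\le p$. The \textbf{Poincar\'e inequality} $P_j(p,q)$ holds, with
constants $C_P,\lambda\ge1$ and $r_0\in(0,\infty]$, if for every ball $B_r$
with $r\le r_0$ and every $v\in V^j$ there is $z\in Z^j(B_r)$ such that
\[
\|v-z\|_{p,B_r}\le C_Pr\|dv\|_{q,B_{\lambda r}}.
\]
We write $P_{\le k}(p,q)$ if this holds for $j=0,\dots,k$.
\end{definition}
In particular, under $P_j(p,q)$,
\begin{align}\label{exact}
v\in V^j,\ dv=0\text{ in }B_{\lambda r}
\quad\Longrightarrow\quad v=z\text{ in }B_r\text{ for some }z\in Z^j(B_r).
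\end{align}

\subsection{Examples}
On a Euclidean ball $B_r$, the operator $T$ of Iwaniec and Lutoborski
\cite{IL} satisfies
\begin{align}\label{IL}
v=dTv+Tdv,\qquad|Tv(x)|\le C\int_{B_r}\frac{|v(y)|}{|x-y|^{n-1}}\,dy,
\end{align}
where $dTv$ stands for a constant in degree zero. After a cut-off, this gives
the unweighted inequalities in interior balls. For the tangential complex it
therefore suffices to check balls centred on $\partial\Omega$: if $B_{2r}$
meets $\partial\Omega$, then $B_r$ lies in such a ball of radius $3r$.

\begin{proposition}
Let $\Omega\subset\R^n$ be bounded and open, and let $\R^n\setminus\Omega$ be
the closure of a uniform domain $\Omega'$. Then the tangential complex
satisfies $P_{\le1}(2,2)$.
\end{proposition}
\begin{proof}
Let $B_r$ be centred on $\partial\Omega$, with $r\le1$. We use three properties
of uniform domains, with constants depending on $\Omega'$. First,
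$|\Omega'\cap B_r|\ge cr^n$. Second, by \cite{BS},
$\inf_{a}\|\phi-a\|_{L^2(\Omega'\cap B_{3r})}
\le Cr\|d\phi\|_{L^2(\Omega'\cap B_{Lr})}$. Third, there is a bounded extension
operator $W^{1,2}(\Omega')\to W^{1,2}(\R^n)$ by \cite{Jo}. The first property
gives $P_0(2,2)$ in $B_r$ with $z=0$.

Let $v\in V^1$. By \eqref{IL}, $v=\alpha+d\phi$ in $B_{Lr}$ with
$\|\alpha\|_{L^2(B_{Lr})}\le Cr\|dv\|_{L^2(B_{Lr})}$. In $\Omega'$ we have
$d\phi=-\alpha$. Subtract a constant from $\phi$, cut off between $B_{2r}$ and
$B_{3r}$, and extend from $\Omega'$. This gives $\tilde\phi\in W^{1,2}(\R^n)$
with $\tilde\phi=\phi$ in $\Omega'\cap B_{2r}$ and
$\|d\tilde\phi\|_{L^2}\le C\|\alpha\|_{L^2(B_{Lr})}$. Let
$\eta\in C_c^\infty(B_{2r})$ equal $1$ on $B_r$. Then
$\psi=\eta(\phi-\tilde\phi)$ vanishes a.e.\ in $\Omega'$, hence at each of its
Lebesgue points in $\overline{\Omega'}$. Thus $\psi\in W_0^{1,2}(\Omega)$ by
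\cite[Theorems 6.2.1 and 9.1.3]{AH}, and $v-d\psi=\alpha+d\tilde\phi$ in $B_r$.
\end{proof}

The next example shows that weights far outside $A_p$ are allowed.

\begin{proposition}
Let $k\le n-2$ and write $x=(x',x'')$ with $x'\in\R^{k+2}$. On
$M=\{x'\ne0\}$, with $w=|x'|^\alpha$ and any $\alpha\ge(k+1)p$, the natural
complex satisfies $P_{\le k}(p,p)$.
\end{proposition}
\begin{proof}
By scaling and \eqref{IL}, it suffices to treat $B_{1/2}(0)\cap M$. For
$0\le t\le1$ let $H_t(x)=(x'+tx'/|x'|,x'')$. This map is injective, has
Jacobian at least $1$, and satisfies $|DH_t|=1+t/|x'|$. Hence $H_t^\ast$ is
bounded on $L^p(w)$ in degrees at most $k+1$. For $v\in V^j$ with $j\le k$,
Cartan's formula reads $v=H_1^\ast v-dKv-Kdv$ on $B_1\cap M$, where $K$ is
bounded from $L^p(B_2,w)$ to $L^p(B_1,w)$.

The Lipschitz domain $S=\{1<|x'|<2,\ |x''|<1\}$ has the homotopy type of
$\mathbb{S}^{k+1}$. By \cite{CM} we can write $v=z+u$ on $S$, with
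$\|u\|_{L^p(S)}\le C\|dv\|_{L^p(S)}$, where $z$ is constant if $j=0$ and
$z\in dW^{1,p}(S)$ otherwise. Then $v-(H_1^\ast z-dKv)=H_1^\ast u-Kdv$, and a
cut-off finishes the proof.
\end{proof}

\subsection{Gehring's lemma}
We need a local version of the lemma of \cite{Ge,GM} for doubling measures, and
we include its standard proof.

\begin{lemma}\label{gehring}
Let $0<a<1$, $L\ge2$, $K\ge1$ and $\theta_0=3^{-Q}/2$. Let $g,h\ge0$ be
integrable on $B_{2r}=B_{2r}(x_0)$. Suppose that
\[
\fint_{B_\rho(x)}g\le\theta_0\fint_{B_{L\rho}(x)}g
+K\Big(\fint_{B_{L\rho}(x)}g^a\Big)^{1/a}+\fint_{B_{L\rho}(x)}h
\]
whenever $|x-x_0|+L\rho\le2r$. Then there are $\epsilon_0>0$ and $C$, depending
only on $a,L,K,C_D,Q$, such that for $0\le\epsilon\le\epsilon_0$,
\[
\|g\|_{1+\epsilon,B_r}\le C\big(\|g\|_{1,B_{2r}}+\|h\|_{1+\epsilon,B_{2r}}\big).
\]
\end{lemma}
\begin{proof}
Put $\psi=(1-|x-x_0|/(2r))_+$, $G=\psi^Qg$ and $H=\psi^Qh$. If $x\in B_{2r}$
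and $L\rho>r\psi(x)$, then $\psi\le C\min\{1,\rho/r\}$ on $B_\rho(x)$. So
\eqref{doubling} gives $\fint_{B_\rho(x)}G\le t_0:=C\|g\|_{1,B_{2r}}$.

Let $t>t_0$ and let $x$ be a Lebesgue point of $G$ with $G(x)>t$. Among the
radii $\rho$ with $\fint_{B_\rho(x)}G>t$, choose one larger than half their
supremum. Then $L\rho\le r\psi(x)$, so $\psi$ varies by a factor of at most $3$
on $B_{L\rho}(x)$. The averages of $G$ over $B_{L\rho}(x)$ and $B_{5L\rho}(x)$
are at most $t$. The hypothesis therefore gives
$t\le C(\fint_{B_{L\rho}}G^a)^{1/a}+C\fint_{B_{L\rho}}H$, and hence
\[
\int_{B_{5L\rho}}G\le Ct\,\m(B_{L\rho})
\le Ct^{1-a}\int_{B_{L\rho}\cap\{G>ct\}}G^a+C\int_{B_{L\rho}\cap\{H>ct\}}H.
\]
By Vitali's covering lemma,
$\int_{\{G>t\}}G\le Ct^{1-a}\int_{\{G>ct\}}G^a+C\int_{\{H>ct\}}H$. Multiplying
by $\epsilon t^{\epsilon-1}$ and integrating over $(t_0,T)$, we get
\[
\int G\min\{G,T\}^\epsilon\le t_0^\epsilon\int G
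+C\epsilon\int G\min\{G,T\}^\epsilon+C\int H^{1+\epsilon}.
\]
For small $\epsilon$ we absorb the middle term and let $T\to\infty$.
\end{proof}

\section{Crucial estimates}\label{crucial}
\subsection{Local gauges}
Consider a family of balls $B_{\rho_i}(x_i)$. A tuple $I=(i_0,\dots,i_l)$, with
repetitions allowed, is an \emph{$l$-simplex} if the corresponding balls have a
common point and the ratio of any two of their radii is at most $2$. Its face
$I_t$ is obtained by deleting $i_t$. We put $\rho_I=\rho_{i_0}$ and
$aB_I=B_{a\rho_I}(x_{i_0})$.

\begin{lemma}\label{cochain}
Assume $P_{\le k}(p,q)$. Let $v\in V^k$ and let all $\rho_i\le cr_0$. To each
$l$-simplex $I$ with $0\le l\le k$ one can assign $v_I\in V^{k-l}$ with the
following properties. Put $c_I=dv$ if $l=0$, and
$c_I=\sum_{t=0}^l(-1)^tv_{I_t}$ if $1\le l\le k+1$.
\begin{enumerate}[(i)]
\item If $l\le k$, then $dv_I=c_I$ in $B_I$ and
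$\|v_I\|_{p,B_I}\le C\rho_I^{l+1}\|dv\|_{q,LB_I}$.
\item If $l=k+1$, then $c_I\in V^0$ is constant on $B_I$, and there
$|c_I|\le C\rho_I^{k+1}\|dv\|_{q,LB_I}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Set $a_{k+1}=1$ and $a_{l-1}=2(\lambda^2a_l+3)$. We prove (i) on the larger
ball $a_lB_I$ by induction on $l$, allowing $L$ to grow at each step. For $l=0$
take $v_I=v-z$, with $z$ given by $P_k(p,q)$ on $a_0B_I$.

Let $1\le l\le k+1$. Each face of $I$ satisfies
$\lambda^2a_lB_I\subset a_{l-1}B_{I_t}$. On $\lambda^2a_lB_I$ we thus have
$dc_I=\sum_t(-1)^tc_{I_t}=0$, since the terms cancel in pairs. We also have
\begin{align}\label{cI}
\|c_I\|_{p,\lambda^2a_lB_I}\le C\rho_I^l\|dv\|_{q,LB_I}.
\end{align}
If $l\le k$, then \eqref{exact} gives $\beta\in V^{k-l}$ with $c_I=d\beta$ in
$\lambda a_lB_I$. Apply $P_{k-l}(p,q)$ to $\beta$ on $a_lB_I$ and set
$v_I=\beta-z$. As $q\le p$, \eqref{cI} gives (i). If $l=k+1$, then $c_I$ has
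degree zero, and \eqref{exact} and \eqref{cI} give (ii).
\end{proof}

To glue these gauges, take finitely many of the balls, with ratios of radii at
most $2$. Let $\varphi_i$ be Lipschitz functions vanishing outside them, with
$\sum\varphi_i=1$ on an open set $U$. Define
\[
W_I=\varphi_{i_0}\,d\varphi_{i_1}\wedge\dots\wedge d\varphi_{i_l},\qquad
u^{(l)}=\sum_IW_I\wedge v_I,\qquad\xi^{(l)}=\sum_IW_I\wedge c_I,
\]
where the sums run over $l$-simplices. Then $u^{(l)}\in V^k$ for $l\le k$, and
$\xi^{(0)}=dv$ in $U$.

At a.e.\ $x\in U$, only indices with $\varphi_i(x)\ne0$ contribute, and every
tuple of such indices is a simplex. Insert the definition of $c_I$ in
$\xi^{(l+1)}$. The terms with $t\ge1$ vanish on summing over $i_t$, because
$\sum d\varphi_i=0$. In the term with $t=0$ we use $\sum\varphi_i=1$. Thus
$\xi^{(l+1)}=\sum_IdW_I\wedge v_I$, summed over $l$-simplices, and the Leibniz
rule gives
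\[
du^{(l)}=\xi^{(l+1)}+(-1)^l\xi^{(l)}\qquad\text{in }U,\quad0\le l\le k.
\]
With signs depending only on $l$ and $k$, we conclude that
\begin{align}\label{weil}
dv=du+\xi\quad\text{in }U,\qquad\text{where}\quad
u=\sum_{l=0}^k\pm u^{(l)},\quad\xi=\pm\xi^{(k+1)}.
\end{align}

\subsection{Approximation by bounded forms}
\begin{lemma}[Splitting lemma]\label{splitting}
Assume $P_{\le k}(p,q)$. Let $v\in V^k$, let $U$ be bounded and open, and let
$\rho\le cr_0$. Then there is $u\in V^k$ such that
\begin{align*}
\|u\|_{p,B_\rho(x)}&\le C\rho\,\|dv\|_{q,B_{L\rho}(x)}&&\text{for all }x\in U,\\
|dv(x)-du(x)|&\le C\|dv\|_{q,B_{L\rho}(x)}&&\text{for a.e. }x\in U.
\end{align*}
\end{lemma}
\begin{proof}
Use \eqref{weil} with those balls of a $\rho$-partition which meet $U$. For an
$l$-simplex, $|W_I|\le C\rho^{-l}$ and $W_I=0$ outside $B_I$. The number of
simplices with $l\le k+1$ for which $B_I$ meets $B_\rho(x)$ is bounded. Both
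estimates now follow from Lemma \ref{cochain}.
\end{proof}

The next lemma takes the place of the Sobolev--Poincar\'e inequality. What
matters is the $L^1$ norm in the last term.

\begin{lemma}\label{divcurl}
Assume $P_{\le k}(p,p)$ and let $r\le cr_0$. Let $E$ be a limit in
$L^p(B_{3r})$ of elements of $dV^k$. Let $S,f\in L^{p'}(B_{3r})$ satisfy
$\int\langle S,d\phi\rangle=\int\langle f,\phi\rangle$ for all $\phi\in V^k$
supported in $B_{3r}$. Let $\eta:M\to[0,1]$ be $1/r$-Lipschitz, equal to $1$ on
$B_r$ and to $0$ outside $B_{2r}$. Then for $0<\delta\le1$,
\[
\Big|\fint_{B_{3r}}\eta\langle S,E\rangle\Big|\le C\|E\|_{p,B_{3r}}
\big(\delta\|S\|_{p',B_{3r}}+\delta r\|f\|_{p',B_{3r}}
+\delta^{-Q}\|S\|_{1,B_{3r}}\big).
\]
\end{lemma}
\begin{proof}
By continuity we may assume $E=dv$ with $v\in V^k$. Apply Lemma
\ref{splitting} with $U=B_{2r}$ and $\rho=\delta r/L$. Summing its first
estimate over a maximal $\rho$-separated subset of $U$, and using
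\eqref{doubling} in the second, we obtain
\[
\|u\|_{p,B_{2r}}\le C\delta r\|E\|_{p,B_{3r}},\qquad
\|E-du\|_{L^\infty(B_{2r})}\le C\delta^{-Q}\|E\|_{p,B_{3r}}.
\]
Testing with $\phi=\eta u$ gives
\[
\int\eta\langle S,E\rangle=\int\eta\langle S,E-du\rangle
+\int\eta\langle f,u\rangle-\int\langle S,d\eta\wedge u\rangle,
\]
and H\"older's inequality finishes the proof.
\end{proof}

\subsection{Higher integrability}
Let $\mathcal{A}(x,\xi)$ be a Carath\'eodory map on $(k+1)$-forms with
\begin{align}\label{elliptic}
\langle\mathcal{A}(x,\xi),\xi\rangle\ge\gamma|\xi|^p,\qquad
|\mathcal{A}(x,\xi)|\le\gamma^{-1}|\xi|^{p-1}.
\end{align}
Since the boundary condition is built into the complex, the following theorem
covers interior and boundary balls at once.

\begin{theorem}\label{meyers}
Assume $P_{\le k}(p,p)$. There is $s_0>p$, depending only on the data, with the
following property. Let $r\le cr_0$, let $E$ be a limit in $L^p(B_{2r})$ of
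elements of $dV^k$, and let $F,f\in L^{p'}(B_{2r})$. Suppose that
\[
\int\langle\mathcal{A}(x,E)-F,d\phi\rangle=\int\langle f,\phi\rangle
\]
for all $\phi\in V^k$ supported in $B_{2r}$. Then for $p\le s\le s_0$,
\[
\|E\|_{s,B_r}^{p-1}\le C\big(\|E\|_{p,B_{2r}}^{p-1}
+\|F\|_{\frac{s}{p-1},B_{2r}}+r\|f\|_{p',B_{2r}}\big).
\]
\end{theorem}
\begin{proof}
Let $x_0$ be the centre of $B_r$ and let $|x-x_0|+3\rho\le2r$. Apply Lemma
\ref{divcurl} on $B_\rho(x)$ with $S=\mathcal{A}(\cdot,E)-F$. By
\eqref{elliptic} and Young's inequality,
\begin{multline}\label{RH}
\fint_{B_\rho(x)}|E|^p\le C\delta\fint_{B_{3\rho}(x)}|E|^p
+C_\delta\Big(\fint_{B_{3\rho}(x)}|E|^{p-1}\Big)^{p'}\\
+C_\delta\fint_{B_{3\rho}(x)}|F|^{p'}
+C_\delta\,\rho^{p'}\fint_{B_{3\rho}(x)}|f|^{p'}.
\end{multline}
Fix $\delta$ so that $C\delta\le\theta_0$.

To handle the last term, extend $f$ by zero, put $r_m=2^{2-m}r$ and define
\[
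h_0=\sum_{m\ge0}r_m^{p'}f_m,\qquad f_m(y)=\fint_{B_{r_m}(y)}|f|^{p'}.
\]
Then $\rho^{p'}\fint_{B_{3\rho}(x)}|f|^{p'}\le Ch_0(y)$ for all
$y\in B_{3\rho}(x)$. Write $\Gamma=\|f\|_{p',B_{2r}}^{p'}$. Fubini's theorem
and \eqref{doubling} give $\|f_m\|_{1,B_{2r}}\le C\Gamma$, and
$f_m\le C2^{mQ}\Gamma$ on $B_{2r}$. Hence
$\|f_m\|_{1+\epsilon,B_{2r}}\le C2^{mQ\epsilon}\Gamma$, and
$\|h_0\|_{1+\epsilon,B_{2r}}\le Cr^{p'}\Gamma$ if $Q\epsilon\le1$. By
\eqref{RH}, Lemma \ref{gehring} applies with $g=|E|^p$, $a=1/p'$,
$h=C(|F|^{p'}+h_0)$ and $1+\epsilon=s/p$. This proves the theorem.
\end{proof}

\section{Main results}\label{main}
\begin{theorem}\label{open}
Assume $P_{\le k}(p,p)$. Then there is $q\in(1,p)$, depending only on the data,
such that $P_{\le k}(p,q)$ holds. That is, for $j\le k$, $r\le cr_0$ and
$v\in V^j$ there is $z\in Z^j(B_r)$ with
\[
\Big(\fint_{B_r}|v-z|^p\Big)^{1/p}\le Cr\Big(\fint_{B_{Lr}}|dv|^q\Big)^{1/q}.
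\]
\end{theorem}

\begin{remark}
If $k=0$ and $V^0$ consists of the Lipschitz functions with bounded support,
this is the Keith--Zhong theorem for weighted manifolds. If instead $V^0$
consists of the Lipschitz functions compactly supported in
$\Omega\subset M=\R^n$, then $P_0(p,p)$ expresses the uniform $p$-fatness of
$\R^n\setminus\Omega$, and we recover Lewis's theorem.
\end{remark}

\begin{remark}
The hypothesis in lower degrees cannot be omitted. Take the flat complex on
$\R^2$ with the doubling weight $w=(1+|x_1|)^\alpha$, $\alpha>p-1$. Integrating
$dv$ in the variable $x_2$ shows that $P_1(p,p)$ holds with $r_0=\infty$. For
large $r$ choose $v$ with $dv=\mathbf{1}_{\{|x_1|<1\}}dx_1\wedge dx_2$ in
$B_{Lr}(0)$, and let $u=v-z$ with $z$ exact. Testing $du$ with a cut-off
function in $B_r$ gives
\[
cr\le r^{-1}\int_{B_r}|u|\,dx\le Cr^{-1/p}\Big(\int_{B_r}|u|^pw\,dx\Big)^{1/p}.
\]
Hence $\|u\|_{p,B_r}\ge cr^{1-(\alpha+1)/p}$, whereas
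$r\|dv\|_{q,B_{Lr}}\le Cr^{1-(\alpha+1)/q}$. So the conclusion of Theorem
\ref{open} fails in degree $1$ for every $q<p$.
\end{remark}

\begin{proof}[Proof of Theorem \ref{open}]
Since $P_{\le k}$ contains $P_{\le j}$ for $j\le k$, it suffices to treat
$j=k$. Let $s=s_0>p$ be given by Theorem \ref{meyers} for
$\mathcal{A}(\xi)=|\xi|^{p-2}\xi$. Let $q$ be the exponent conjugate to
$s/(p-1)$, so that $1<q<p$. Fix $v\in V^k$ and put
\[
\mathcal{N}(x,r)=\inf\big\{r^{-1}\|u\|_{p,B_r(x)}:\ u\in V^k,\ du=dv
\text{ in }B_r(x)\big\}.
\]
For any $u\in V^k$, applying $P_k(p,p)$ to $v-u$ shows that
\begin{align}\label{relax}
\mathcal{N}(x,r)\le r^{-1}\|u\|_{p,B_r(x)}+C_P\|dv-du\|_{p,B_{\lambda r}(x)}.
\end{align}
Throughout the proof, $r,R\le cr_0$.\smallskip

\textbf{Step 1.} We claim that
\begin{align}\label{glue}
\mathcal{N}(x,4\lambda r)\le C\sup_{|y-x|<5\lambda^2r}\mathcal{N}(y,r/2).
\end{align}
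Take the balls of an $r/2$-partition which meet $B_{4\lambda^2r}(x)$. Let $u_i$
be competitors for $\mathcal{N}(x_i,r/2)$ and put $u=\sum\varphi_iu_i$. Then
$dv-du=-\sum d\varphi_i\wedge u_i$ in $B_{4\lambda^2r}(x)$. By \eqref{relax}
and bounded overlap,
$\mathcal{N}(x,4\lambda r)\le Cr^{-1}\max_i\|u_i\|_{p,B_{r/2}(x_i)}$, which
proves \eqref{glue}.\smallskip

\textbf{Step 2.} We claim that for every $\theta>0$,
\begin{align}\label{decay}
\mathcal{N}(x,r)\le\theta\,\mathcal{N}(x,4\lambda r)
+C_\theta\|dv\|_{q,B_{4\lambda r}(x)}.
\end{align}
All balls in this step are centred at $x$. Let $U=B_{4\lambda r}$ and
$\kappa>\mathcal{N}(x,4\lambda r)$. Choose $u_0\in V^k$ with $du_0=dv$ in $U$
and $\|u_0\|_{p,U}\le4\lambda r\kappa$. Put $\ell=\tau r$, where
$0<\tau\le1/2$ will be chosen later.

Let $X$ be the closure of $\{(\phi,d\phi):\phi\in V^k\}$ in
$L^p(U)\times L^p(U)$. Let $(a,E)$ minimize the convex coercive functional
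\[
\int_U\big(|u_0-a|^p+\ell^p|E|^p\big)
\]
over $X$. Put $b=u_0-a$ and $e=|b|^p+\ell^p|E|^p$. Comparison with $(0,0)$
gives
\begin{align}\label{energy}
\fint_Ue\le C(r\kappa)^p.
\end{align}
The Euler--Lagrange equation is
\begin{align}\label{EL}
\ell^p\int_U\langle|E|^{p-2}E,\Psi\rangle=\int_U\langle|b|^{p-2}b,\phi\rangle
\qquad\text{for all }(\phi,\Psi)\in X.
\end{align}
Theorem \ref{meyers}, with $F=0$ and $f=\ell^{-p}|b|^{p-2}b$, together with
\eqref{energy} yields
\begin{align}\label{Es}
\|E\|_{s,B_{2\lambda r}}\le C_\tau\kappa.
\end{align}

Now define
\[
\zeta(y)=\Big(\exp\Big(-\frac{\operatorname{dist}(y,B_{\lambda r})}{2\ell}\Big)
-\sigma\Big)_+,\qquad\sigma=\exp\Big(-\frac1{2\tau}\Big).
\]
Then $\zeta\ge1/2$ on $B_{\lambda r}$, $\zeta=0$ outside $B_{2\lambda r}$, and
$\ell|d\zeta|\le(\zeta+\sigma)/2$. The pair $(b,dv-E)$ belongs to $X$, and
hence so does $(\zeta b,\ \zeta(dv-E)+d\zeta\wedge b)$. Inserting the latter in
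\eqref{EL} and using $(\ell|E|)^{p-1}|b|\le e$, we find
\[
\int_U\zeta e\le\ell^p\int_U\zeta|E|^{p-1}|dv|+\frac12\int_U(\zeta+\sigma)e.
\]
We absorb $\frac12\int\zeta e$. H\"older's inequality, \eqref{energy} and
\eqref{Es} then give
\[
\fint_{B_{\lambda r}}e\le C\sigma(r\kappa)^p
+C_\tau r^p\kappa^{p-1}\|dv\|_{q,U}.
\]
Choose $\phi_i\in V^k$ with $(\phi_i,d\phi_i)\to(a,E)$. Applying \eqref{relax}
to $u=u_0-\phi_i$ and letting $i\to\infty$, we obtain
\begin{align*}
\mathcal{N}(x,r)&\le r^{-1}\|b\|_{p,B_r}+C_P\|E\|_{p,B_{\lambda r}}\\
&\le C\tau^{-1}\sigma^{1/p}\kappa+C_\tau\kappa^{1/p'}\|dv\|_{q,U}^{1/p}.
\end{align*}
Since $\tau^{-1}\sigma^{1/p}\to0$ as $\tau\to0$, we can fix $\tau$ so that the
first term is at most $\theta\kappa/2$. Young's inequality and the limit
$\kappa\to\mathcal{N}(x,4\lambda r)$ give \eqref{decay}.\smallskip

\textbf{Step 3.} Fix $x_0$ and $R$, and put $L_0=10\lambda^2$. Let
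$\mathcal{F}$ be the set of pairs $(x,r)$ with $|x-x_0|+L_0r\le L_0R$, and let
\[
\mathcal{N}^\ast=\sup_{(x,r)\in\mathcal{F}}(r/R)^Q\mathcal{N}(x,r).
\]
By $P_k(p,p)$ and \eqref{doubling},
$\mathcal{N}^\ast\le C\|dv\|_{p,B_{L_0R}(x_0)}<\infty$. If
$(x,r)\in\mathcal{F}$ and $|y-x|<5\lambda^2r$, then $(y,r/2)\in\mathcal{F}$.
So \eqref{glue}, \eqref{decay} and \eqref{doubling} imply
\[
\mathcal{N}^\ast\le C\theta\,\mathcal{N}^\ast+C_\theta\|dv\|_{q,B_{L_0R}(x_0)}.
\]
Taking $\theta$ small, we get
$\mathcal{N}(x_0,R)\le\mathcal{N}^\ast\le C\|dv\|_{q,B_{L_0R}(x_0)}$.

Finally let $R=\lambda r$. If the right-hand side is zero, the theorem follows
from \eqref{exact}. Otherwise there is $u\in V^k$ with $du=dv$ in
$B_{\lambda r}$ and $\|u\|_{p,B_{\lambda r}}\le Cr\|dv\|_{q,B_{Lr}}$. By
\eqref{exact}, $v-u$ agrees in $B_r$ with some $z\in Z^k(B_r)$, and this $z$
has the required property.
\end{proof}

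For forms, even the passage to larger exponents is not obvious, because the
gauge $z$ ranges over an infinite-dimensional space. The next theorem provides
one gauge which works for all exponents.

\begin{theorem}\label{pointwise}
Assume $P_{\le k}(p,p)$ and let $q<p$ be as in Theorem \ref{open}. For
$r\le cr_0$ and $v\in V^k$ there is $z$ in the $L^p(B_r)$-closure of $Z^k(B_r)$
such that
\begin{align}\label{potential}
|v(x)-z(x)|\le Cr\sum_{m=0}^\infty2^{-m}\|dv\|_{q,B_{2^{-m}Lr}(x)}
\qquad\text{for a.e. }x\in B_r.
\end{align}
Consequently, for $q<s<\infty$ and $\Gamma=\|dv\|_{s,B_{(L+1)r}}$,
\begin{align*}
\|v-z\|_{\frac{Qs}{Q-s},B_r}&\le C_sr\Gamma&&\text{if }s<Q,\\
\fint_{B_r}\exp\Big(\frac{c|v-z|}{r\Gamma}\Big)&\le C
&&\text{if }s=Q\text{ and }\Gamma>0,\\
\|v-z\|_{L^\infty(B_r)}&\le C_sr\Gamma&&\text{if }s>Q.
\end{align*}
\end{theorem}
\begin{proof}
Put $R=\lambda r$ and $\rho_m=2^{1-m}R$. Level $0$ consists of the single ball
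$B_{2R}$, with a $1/R$-Lipschitz cut-off function equal to $1$ on $B_R$. Level
$m\ge1$ consists of the balls of a $\rho_m$-partition which meet $B_R$. By
Theorem \ref{open}, we may apply Lemma \ref{cochain} with exponent $q$ to the
union of all levels. For each level, \eqref{weil} gives
\[
dv=du_m+\xi_m\qquad\text{in }B_R.
\]
Here $\xi_0=0$ in $B_R$, and $\|u_m\|_{p,B_R}\le C\rho_m\|dv\|_{p,B_{LR}}$ as
in the proof of Lemma \ref{divcurl}.

To compare consecutive levels, we work on $B_R\times(0,1)$ with the functions
$(1-t)\varphi_i$ from level $m$ and $t\varphi_i$ from level $m+1$. They sum to
$1$. The computation leading to \eqref{weil} applies to them unchanged, with
$v_I$ and $c_I$ independent of $t$. It shows that the resulting form
$\Xi=\pm\sum_Ic_IW_I$, summed over $(k+1)$-simplices, is closed.

Write $\Xi=\xi(t)+dt\wedge\vartheta(t)$. Then $\xi(t)$ and $\vartheta(t)$ are
polynomials in $t$, with coefficients in $V^{k+1}$ and $V^k$ respectively.
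Moreover $\xi(0)=\xi_m$, $\xi(1)=\xi_{m+1}$ and $\partial_t\xi=d\vartheta$ in
$B_R$. So $h_m=\int_0^1\vartheta(t)\,dt\in V^k$ satisfies
$dh_m=\xi_{m+1}-\xi_m$ in $B_R$. Each term of $\vartheta$ contains exactly $k$
factors $d\varphi_i$. Hence Lemma \ref{cochain}(ii) gives
\begin{align}\label{hm}
|h_m(x)|\le C\rho_m\|dv\|_{q,B_{L\rho_m}(x)}\qquad\text{for a.e. }x\in B_R.
\end{align}
In particular $\|h_m\|_{p,B_R}\le C\rho_m\|dv\|_{p,B_{LR}}$.

The form $v-u_J-\sum_{m<J}h_m$ belongs to $V^k$ and is closed in $B_R$. By
\eqref{exact} it agrees in $B_r$ with an element of $Z^k(B_r)$. As
$J\to\infty$ it converges in $L^p(B_r)$ to $z=v-\sum_mh_m$, and \eqref{hm}
gives \eqref{potential}.

The consequences follow by Hedberg's argument (see \cite{AH}). Let $g^q$ be the
Hardy--Littlewood maximal function of $|dv|^q\mathbf{1}_{B_{(L+1)r}}$, so that
$\|g\|_{s,B_r}\le C_s\Gamma$. The sum in \eqref{potential} is at most
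$\sum_m2^{-m}\min\{g(x),C2^{mQ/s}\Gamma\}$. In the three cases, this is bounded
by $C_sg^{1-s/Q}\Gamma^{s/Q}$, by $C\Gamma\log(2+g/\Gamma)$ and by $C_s\Gamma$
respectively.
\end{proof}

In the top degree, our hypothesis is a familiar one.

\begin{theorem}\label{Ap}
Let $w$ be a doubling weight on $\R^n$. The flat complex satisfies
$P_{\le n-1}(p,p)$ with $r_0=\infty$ if and only if $w\in A_p$. Moreover,
$P_{\le n-1}(p,q)$ with $r_0=\infty$ and $q>1$ implies $w\in A_q$.
\end{theorem}
\begin{remark}
Thus Theorem \ref{open} with $k=n-1$ recovers Muckenhoupt's theorem \cite{Mu}
that every $A_p$ weight lies in $A_q$ for some $q<p$. The conditions
$P_{\le k}(p,p)$ form a chain of open-ended conditions leading from the
$p$-admissible weights ($k=0$) to $A_p$.
\end{remark}
\begin{proof}[Proof of Theorem \ref{Ap}]
If $w\in A_p$, Lebesgue averaging over balls of a given radius is bounded on
$L^p(w)$, uniformly in the radius. Splitting the kernel in \eqref{IL}
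dyadically shows that $T$ has norm at most $Cr$ on $L^p(B_{2r},w)$. After a
cut-off this gives $P_{\le n-1}(p,p)$.

Conversely, assume $P_{\le n-1}(p,q)$ with $1<q\le p$. We may take $N=1$. Let
$g\ge0$ be bounded and vanish outside $B_r$. With $L$ from Lemma
\ref{splitting}, choose $v\in V^{n-1}$ with $dv=g\,dx$ in $B_{(2L+2)r}$. Apply
that lemma with $\rho=r$ and $U=B_{(L+2)r}$. Its first estimate shows that
$u=0$ in $U\setminus B_{(L+1)r}$, so the integral of the $n$-form $du$ over $U$
is zero. Its second estimate then gives
$\int_{B_r}g\,dx\le Cr^n\|g\|_{q,B_r}$. Taking $g=\min\{w^{1-q'},t\}$ on $B_r$
and letting $t\to\infty$, we obtain the $A_q$ condition.
\end{proof}

We return to \eqref{system}. Let $p=2$. We write $u\in\overline{V^k}$ if the
pair $(u,du)$ is a limit in $L^2\times L^2$ of pairs $(u_i,du_i)$ with
$u_i\in V^k$.

\begin{theorem}\label{HM}
Let $k\ge1$ and assume $P_{\le k}(2,2)$. Let $A,B$ be measurable fields of
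linear maps on $(k+1)$-forms and $k$-forms respectively, both satisfying
\eqref{elliptic} with $p=2$. Let $F,G,f\in L^2$, and let $u\in\overline{V^k}$
satisfy
\begin{align}\label{weak}
\int\langle A\,du-F,d\phi\rangle=\int\langle f,\phi\rangle,\qquad
\int\langle Bu-G,d\psi\rangle=0
\end{align}
for all $\phi\in V^k$ and $\psi\in V^{k-1}$. There is $s_0>2$, depending only
on the data, such that for $2\le s\le s_0$ and $r\le cr_0$,
\begin{multline*}
\|u\|_{s,B_r}+r\|du\|_{s,B_r}\le C\big(\|u\|_{2,B_{4r}}+r\|du\|_{2,B_{4r}}\\
+\|G\|_{s,B_{4r}}+r\|F\|_{s,B_{4r}}+r^2\|f\|_{2,B_{4r}}\big).
\end{multline*}
\end{theorem}
\begin{remark}
For the tangential complex, \eqref{weak} is the weak form of \eqref{system}. In
the weighted case the coefficients relative to $dx$ are $wA$ and $wB$. Zeroth
order terms can be included in $f$, since only its $L^2$ norm appears.
\end{remark}
\begin{proof}[Proof of Theorem \ref{HM}]
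Theorem \ref{meyers} gives the required bound for $r\|du\|_{s,B_{2r}}$. To
estimate $u$, let $x_0$ be the centre of $B_r$ and let
$|x-x_0|+3\lambda\rho\le2r$. The balls below are centred at $x$. Let
$u_i\in V^k$ approximate $u$. By $P_k(2,2)$ we can write
\[
u_i=\alpha_i+d\beta_i,\qquad\beta_i\in V^{k-1},\qquad
\|\alpha_i\|_{2,B_{3\rho}}\le C\rho\|du_i\|_{2,B_{3\lambda\rho}}.
\]
Apply Lemma \ref{divcurl} in degree $k-1$, with $E=d\beta_i$, $S=Bu-G$ and zero
right-hand side, and let $i\to\infty$. With $Y=\rho\|du\|_{2,B_{3\lambda\rho}}$
we obtain
\begin{multline*}
\Big|\fint_{B_{3\rho}}\eta\langle S,u\rangle\Big|\le CY\|S\|_{2,B_{3\rho}}\\
+C\big(\|u\|_{2,B_{3\rho}}+Y\big)
\big(\delta\|S\|_{2,B_{3\rho}}+\delta^{-Q}\|S\|_{1,B_{3\rho}}\big).
\end{multline*}
By ellipticity of $B$ and Young's inequality,
\[
\fint_{B_\rho}|u|^2\le C\delta\fint_{B_{3\lambda\rho}}|u|^2
+C_\delta\Big(\fint_{B_{3\lambda\rho}}|u|\Big)^2
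+C_\delta\fint_{B_{3\lambda\rho}}\big(|G|^2+r^2|du|^2\big).
\]
Fix $\delta$ with $C\delta\le\theta_0$. After decreasing $s_0$, Lemma
\ref{gehring} gives
\[
\|u\|_{s,B_r}\le C\big(\|u\|_{2,B_{2r}}+\|G\|_{s,B_{2r}}+r\|du\|_{s,B_{2r}}\big)
\]
for the balls centred at $x_0$, which completes the proof.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{maxwell}}]
We use the tangential complex of $\Omega$, with $\mathbb{C}=\R^2$ and vector
fields identified with forms. By the observation after \eqref{IL}, (i) and (ii)
imply $P_{\le1}(2,2)$ for radii up to $r_0/3$. Put
\begin{gather*}
u=E-E_0,\qquad A=\mu^{-1},\qquad B=\varepsilon,\\
F=\mu^{-1}(J_m-\curl E_0),\qquad G=\tfrac{i}{\omega}J_e-\varepsilon E_0,\qquad
f=\omega^2(\varepsilon u-G).
\end{gather*}
Outside $\Omega$, extend $A,B$ by the identity and the fields by zero. Both
tensors satisfy \eqref{elliptic} with constant $\gamma^3$. In $\Omega$ we have
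$A\curl u-F=-i\omega H$, and the curl of this field is $f$. So the first
identity in \eqref{weak} holds for $\phi\in C_c^\infty(\Omega)$, and by density
for all $\phi\in V^1$. Taking $\phi=\nabla\psi$ gives the second identity.

Cover $\overline\Omega$ by finitely many balls of radius $c\min\{r_0,1\}$ and
apply Theorem \ref{HM}. This bounds $u$ and $\curl u$ in $L^s(\Omega)$, and
hence also $E=u+E_0$ and $H=\frac{i}{\omega}(A\curl u-F)$.
\end{proof}

\end{document}
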